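\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{conv}{Convention}
\def\add{\operatorname{\mathsf{add}}}
\def\D{\operatorname{\mathsf{D}}}
\def\db{\operatorname{\mathsf{D^b}}}
\def\dsg{\operatorname{\mathsf{D_{sg}}}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\ge{\geqslant}
\def\gt{\operatorname{gt}}
\def\H{\mathrm{H}}
\def\hom{\operatorname{Hom}}
\def\le{\leqslant}
\def\Lotimes{\otimes^{\mathbf{L}}}
\def\m{\mathfrak{m}}
\def\T{\mathcal{T}}
\def\tr{\operatorname{tr}}
\def\Tr{\operatorname{Tr}}

\begin{document}
\title{Optimal upper bounds for the Rouquier dimension of derived categories over commutative rings}
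\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the Rouquier dimension of the bounded derived category of an $F$-finite strongly $F$-regular ring is equal to the Krull dimension of the ring.
The same equality holds, in any characteristic, for a normal Gorenstein domain with a noncommutative resolution.
For an $F$-pure affine algebra over a perfect field, the Rouquier dimension is at most twice the Krull dimension.
\end{abstract}
\maketitle

\section{Introduction}
A triangulated category has Rouquier dimension at most $n$ if there is one object from which every other is obtained by taking $n$ cones, with sums, summands and shifts allowed freely.
The notion goes back to Bondal and Van den Bergh \cite{BV} and Rouquier \cite{Rou}; we recall it in Definition \ref{def_dim}.

Let $R$ be a commutative noetherian ring, and write $\db(R)$ for the bounded derived category of finitely generated $R$-modules.
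Mifune \cite[Corollary 2.5]{Mif} has shown that
\[
\dim R\le\dim\db(R)
\]
always holds, and has studied rings for which this is an equality.
Our purpose is to prove the equality for large classes of singular rings.
The following theorem lists the principal cases in which it is known.

\begin{thm}[Rouquier, Aihara--Araya--Iyama--Takahashi--Yoshiwaki, Mifune, Favero--Huang, Hanlon--Hicks--Lazarev]\label{prev}
Let $R$ be a commutative noetherian ring of finite Krull dimension $d$.
One has $\dim\db(R)=d$ in each of the following cases.
\begin{enumerate}[\rm(1)]
\item $R$ is regular.
\item $R$ is a Cohen--Macaulay local ring of finite Cohen--Macaulay representation type and $d>0$.
\item $R$ is of finite $d$-syzygy representation type and $d\in\{1,2\}$.
\item $R$ is the coordinate ring of a normal affine complex toric variety.
\end{enumerate}
\end{thm}

In case (1) the upper bound comes from the global dimension \cite{Rou}.
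Cases (2) and (3) are \cite[Proposition 3.3]{Mif}, which builds on \cite{AAITY}, and case (4) is proved in \cite{FH,HHL}.
The argument for (1) also applies when $\End_R(R\oplus G)$ has global dimension exactly $d$ for some module $G$.
Thus the known singular examples depend on a finiteness condition on modules or on a combinatorial structure.
Outside of them, only weaker bounds are available.
Aoki \cite{Aoki} proved that $\dim\db(R)$ is finite for quasi-excellent $R$ of finite Krull dimension.
For $F$-finite $R$, Ballard, Iyengar, Lank, Mukhopadhyay and Pollitz \cite{BILMP} proved that the Frobenius pushforward $F^e_*R$ is a strong generator for $e\gg0$.
Lank and Olander \cite{LO} bounded the Rouquier dimension of a derived splinter by that of a resolution of singularities; with Rouquier's bound for smooth varieties this gives $2d$ when a resolution exists.
Some restriction on the singularities is unavoidable, since no function of $d$ bounds $\dim\db(R)$ for all complete intersections \cite{BIKO}.

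Our main result determines the Rouquier dimension of all $F$-finite strongly $F$-regular rings, the counterparts in prime characteristic of log terminal singularities.

\begin{thm}[Theorem \ref{mthm} and Corollary \ref{refl}]\label{mthm_int}
Let $R$ be an $F$-finite strongly $F$-regular ring of Krull dimension $d$.
Then
\[
\dim\db(R)=d,
\]
and $F^e_*R$ has generation time exactly $d$ for all $e\gg0$.
If $d\ge2$, then the singularity category of $R$ has Rouquier dimension at most $d-2$.
\end{thm}

The last assertion comes from a statement about modules: every reflexive module is built from the one module $F^e_*R$ with $d-2$ cones.
This is an analogue, in every dimension, of Herzog's theorem that two-dimensional quotient singularities are of finite Cohen--Macaulay representation type \cite{Her}.

We prove two further theorems.
The first holds in every characteristic.
Its point is that the global dimension of the resolution does not enter the answer.

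\begin{thm}[Theorem \ref{ncr}]\label{ncr_int}
Let $R$ be a normal Gorenstein domain of finite Krull dimension which has a noncommutative resolution.
Then $\dim\db(R)=\dim R$.
\end{thm}

This covers, for instance, the rings of invariants of all representations of connected semisimple groups in characteristic zero.
The second theorem concerns rings which need not be normal or Cohen--Macaulay, and gives a bound independent of the embedding dimension.

\begin{thm}[Theorem \ref{fpure}]\label{fpure_int}
Let $R$ be an $F$-pure algebra of finite type over a perfect field of prime characteristic.
Then $\dim R\le\dim\db(R)\le2\dim R$.
\end{thm}

We have not been able to decide whether the lower bound in Theorem \ref{fpure_int} is always attained.
Nor do our methods reach arbitrary log terminal singularities in characteristic zero.

The proof of Theorem \ref{mthm_int} follows the pattern of tight closure theory \cite{HH}.
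Starting from the cohomology annihilators of Iyengar and Takahashi \cite{IT}, we find one element $c$ such that multiplication by $c$ on any complex factors through a complex built from $R$ with $d$ cones.
A Frobenius splitting sending $F^e_*c$ to $1$ then removes $c$.
For Theorem \ref{ncr_int} we detect a nonzero composite of coghost maps by a trace, and show that this trace vanishes.
The use of traces over a ring of finite global dimension is modelled on Lenzing \cite{Len}.
Theorem \ref{fpure_int} combines Rouquier's resolution of the diagonal with the flatness properties of perfect rings used by Bhatt and Scholze \cite{BS}.

Section 2 contains the proof of Theorem \ref{mthm_int}.
Theorems \ref{ncr_int} and \ref{fpure_int} are proved in Section 3, and Section 4 is devoted to examples.

\begin{conv}
The letter $R$ always stands for a commutative noetherian ring, and complexes are indexed cohomologically.
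We write $\D(R)$ for the derived category of all $R$-modules and $\dsg(R)$ for the quotient of $\db(R)$ by the perfect complexes.
A perfect complex is always represented by a bounded complex of finitely generated projective modules.
\end{conv}

\section{Proof of the main theorem}
We first fix the terminology on generation and on Frobenius.

\begin{dfn}\label{def_dim}
Let $\T$ be a triangulated category and $G\in\T$.
\begin{enumerate}[\rm(1)]
\item
Let $\langle G\rangle_1$ consist of the direct summands of finite direct sums of shifts of $G$.
For $n>1$, let $\langle G\rangle_n$ consist of the direct summands of those objects $E$ which fit in an exact triangle $X\to E\to Y\to X[1]$ with $X\in\langle G\rangle_{n-1}$ and $Y\in\langle G\rangle_1$.
\item
The {\em generation time} $\gt(G)$ is the infimum of the integers $n\ge0$ with $\T=\langle G\rangle_{n+1}$.
The {\em Rouquier dimension} $\dim\T$ is the infimum of $\gt(G)$ over all $G\in\T$.
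\item
A morphism $f:X\to Y$ is {\em $G$-coghost} if $gf=0$ for all $i\in\mathbb Z$ and all $g:Y\to G[i]$.
\end{enumerate}
\end{dfn}

\begin{dfn}
Let $R$ have prime characteristic $p$.
For $e>0$, let $F^e_*R$ be the ring $R$ regarded as an $R$-algebra through the $e$-th power of Frobenius, and write $F^e_*c$ for $c\in R$ viewed in $F^e_*R$.
The ring $R$ is {\em $F$-finite} if $F_*R$ is a finitely generated module.
An $F$-finite ring $R$ is {\em $F$-pure} if $R\to F_*R$ splits.
It is {\em strongly $F$-regular} if for every $c$ outside the minimal primes there are $e>0$ and an $R$-linear map $\varphi:F^e_*R\to R$ with $\varphi(F^e_*c)=1$.
\end{dfn}

We shall use the following facts.
An $F$-finite ring is excellent of finite Krull dimension \cite{Kunz}, and it is a quotient of a regular ring \cite[Remark 13.6]{Gab}.
A strongly $F$-regular ring is $F$-pure and is a finite product of Cohen--Macaulay normal domains \cite{HH}.
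Composing with a splitting of $R\to F_*R$ shows that, for a given $c$, a map $\varphi$ as above exists for all $e\gg0$.

Our first lemma explains how a splitting is used.
The case $c=1$ is the affine form of the argument of \cite{LO} for derived splinters.

\begin{lem}\label{descent}
Let $S$ be a module-finite commutative $R$-algebra, $c\in S$, and $\varphi:S\to R$ an $R$-linear map with $\varphi(c)=1$.
Let $G\in\db(S)$ and $n>0$.
Suppose that for every $X\in\db(S)$ the morphism $c\cdot1_X$ factors through an object of $\langle G\rangle_n$.
Then $\db(R)=\langle G\rangle_n$, where $G$ is regarded as a complex of $R$-modules.
\end{lem}
\begin{proof}
Let $M\in\db(R)$, and choose $b$ with $\H^i(M)=0$ for $i<b$.
The composite
\[
M\longrightarrow S\Lotimes_RM\xrightarrow{\ c\ }S\Lotimes_RM\xrightarrow{\varphi\otimes1}M
\]
is the identity.
Put $X=\tau^{\ge b}(S\Lotimes_RM)$, which belongs to $\db(S)$.
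The canonical morphism $S\Lotimes_RM\to X$ commutes with $c$, and $\varphi\otimes1$ factors through it in $\D(R)$ by the choice of $b$.
Hence $1_M$ factors through $c\cdot1_X$, and therefore through the restriction to $R$ of an object of $\langle G\rangle_n$.
\end{proof}

The next two results produce the element $c$.
We rely on the following theorem of Dey, Lank and Takahashi \cite{DLT}, which extends \cite{IT}.
If $R$ is excellent of finite Krull dimension, then the ideal of elements that annihilate $\Ext^n_R(X,Y)$ for some $n$ and all finitely generated modules $X,Y$ defines the singular locus of $R$.
The passage from $n$ to $d+1$ is known in greater generality \cite{Kim}; we include the short proof in our case.

\begin{lem}\label{ann}
Let $R$ be an $F$-finite Cohen--Macaulay domain of dimension $d$.
There is a nonzero $a\in R$ such that $a\Ext^{d+1}_R(X,Y)=0$ for all finitely generated modules $X$ and $Y$.
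\end{lem}
\begin{proof}
The zero ideal is not in the singular locus.
So there are $a_0\ne0$ and $n>0$ with $a_0\Ext^n_R(X,Y)=0$ for all finitely generated $X,Y$.
Being a Cohen--Macaulay quotient of a regular ring, $R$ has a canonical module $\omega$.
As $\omega$ is generically free, $b\cdot1_\omega$ factors through a free module for some $b\ne0$.
Then $b\Ext^i_R(\omega,-)=0$ for $i>0$.

Let $N$ be a maximal Cohen--Macaulay module.
Applying $\hom_R(-,\omega)$ to a surjection from a free module onto $\hom_R(N,\omega)$, we get an exact sequence $0\to N\to\omega^{\oplus r}\to N'\to0$ with $N'$ maximal Cohen--Macaulay.
It induces exact sequences
\[
\Ext^i_R(\omega^{\oplus r},Y)\to\Ext^i_R(N,Y)\to\Ext^{i+1}_R(N',Y).
\]
By descending induction on $i$, the element $a_0b^{n-i}$ annihilates $\Ext^i_R(N,Y)$ for $1\le i\le n$, all maximal Cohen--Macaulay $N$, and all finitely generated $Y$.
Every $d$-th syzygy is maximal Cohen--Macaulay, so $a=a_0b^{n-1}$ has the required property.
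\end{proof}

We now pass from modules to complexes.
It is essential that the exponent below does not depend on the amplitude of the complex.

\begin{prop}\label{cube}
Let $d\ge0$, and let $a\in R$ annihilate $\Ext^{d+1}_R(X,Y)$ for all finitely generated modules $X,Y$.
Then for every $X\in\db(R)$ the morphism $a^3\cdot1_X$ factors through an object of $\langle R\rangle_{d+1}$.
\end{prop}
\begin{proof}
For a complex $N$, write $Z(N)$, $B(N)$ and $\H(N)$ for its cycles, boundaries and cohomology, regarded as complexes with zero differential.

Represent $X$ by a bounded complex $X_0$ of finitely generated modules.
Given $X_i$, choose a chain map $P_i\to X_i$ which is surjective on terms and on cycles, where $P_i$ is the direct sum of a perfect complex with zero differential and a contractible perfect complex.
Let $X_{i+1}$ be the kernel.
The sequence $0\to X_{i+1}\to P_i\to X_i\to0$ remains exact after applying $Z$, and hence after applying $B$ and $\H$.
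The modules in $B(P_i)$ and $\H(P_i)$ are projective.
It follows that the modules in $B(X_d)$ and $\H(X_d)$ are $d$-th syzygies, and that each connecting morphism $g_i:X_i\to X_{i+1}[1]$ is zero on cohomology.

Set $N=X_d$, with differential $\partial$, and let $\pi:Z(N)\to\H(N)$ be the projection.
The element $a$ annihilates $\Ext^1_R(W,Y)$ whenever $W$ is a $d$-th syzygy and $Y$ is finitely generated.
So there are graded maps $s:B(N)\to N$ of degree $-1$ and $t:\H(N)\to Z(N)$ of degree $0$ with $\partial s=a$ and $\pi t=a$.
For the same reason $a\cdot1_{\H(N)}$ factors through a perfect complex $Q$ with zero differential.
Put
\[
r=a-s\partial:N\to Z(N),\qquad w=a-t\pi:Z(N)\to B(N),\qquad h=swr.
\]
We have $r\partial=a\partial$, and $w$ restricts to $a$ on $B(N)$.
In particular, $\pi r:N\to\H(N)$ and $t:\H(N)\to N$ are chain maps.
Moreover,
\[
\partial h=awr=a^3-a^2s\partial-a\,t\pi r,\qquad h\partial=a^2s\partial.
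\]
Thus $a^3\cdot1_N$ is homotopic to $t\circ a\circ\pi r$, which factors through $Q$.
A morphism out of $Q$ which is zero on cohomology is zero in $\db(R)$.
Hence $a^3g_d=0$.

Let $g=g_d[d]\circ\cdots\circ g_0$, and complete it to an exact triangle $Y\to X\xrightarrow{g}X_{d+1}[d+1]\to Y[1]$.
Since each $P_i$ lies in $\langle R\rangle_1$, the octahedral axiom gives $Y\in\langle R\rangle_{d+1}$.
As $g\circ(a^3\cdot1_X)=0$, the morphism $a^3\cdot1_X$ factors through $Y$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{mthm}
Let $R$ be an $F$-finite strongly $F$-regular ring of Krull dimension $d$.
Then $\db(R)=\langle F^e_*R\rangle_{d+1}$ for all $e\gg0$.
Consequently, $\gt(F^e_*R)=\dim\db(R)=d$ for all $e\gg0$.
\end{thm}
\begin{proof}
Treating the factors of $R$ separately, we may assume that $R$ is a Cohen--Macaulay domain.
Take $a$ as in Lemma \ref{ann}.
For all $e\gg0$ there is an $R$-linear map $\varphi:F^e_*R\to R$ with $\varphi(F^e_*a^3)=1$.
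Put $S=F^e_*R$ and $c=F^e_*a^3$.
As a ring $S$ is $R$, with $c$ corresponding to $a^3$.
By Proposition \ref{cube}, for every $X\in\db(S)$ the morphism $c\cdot1_X$ factors through an object of $\langle S\rangle_{d+1}$.
Lemma \ref{descent} yields $\db(R)=\langle S\rangle_{d+1}$.
Together with \cite[Corollary 2.5]{Mif}, we obtain $d\le\dim\db(R)\le\gt(S)\le d$.
\end{proof}

For reflexive modules, two cones can be saved.

\begin{cor}\label{refl}
Let $R$ be an $F$-finite strongly $F$-regular ring of Krull dimension $d\ge2$.
For all $e\gg0$, every finitely generated reflexive $R$-module is a direct summand in $\db(R)$ of a complex
\[
0\to G^{2-d}\to\cdots\to G^{-1}\to G^0\to0
\]
whose terms are finite direct sums of copies of $F^e_*R$.
In particular, $\dim\dsg(R)\le d-2$.
\end{cor}
\begin{proof}
We may assume that $R$ is a domain of dimension at most $d$.
Keep the notation $a,S,c,\varphi$ of the previous proof.
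Then $c$ annihilates $\Ext_S^{d+1}$ of finitely generated $S$-modules.
Let $M$ be reflexive, and set $M^*=\hom_R(M,R)$ and $X=\hom_R(M^*,S)$.
The maps $R\to S\xrightarrow{c}S\xrightarrow{\varphi}R$ induce a factorization
\[
M\to X\xrightarrow{\ c\ }X\to M
\]
of $1_M$.
A finite free presentation of $M^*$ shows that $X$ is a second syzygy over $S$.
Hence $c\Ext_S^{d-1}(X,Y)=0$ for all finitely generated $S$-modules $Y$.

Take a resolution of $X$ by finitely generated free $S$-modules, and let $G$ be its part in degrees $2-d,\dots,0$.
There is an exact triangle $G\to X\to\Omega_S^{d-1}X[d-1]\to G[1]$, whose second morphism is annihilated by $c$.
So $c\cdot1_X$ factors through $G$, and $M$ is a direct summand of $G$.
Finally, every object of $\dsg(R)$ is a shift of a second syzygy, and second syzygies over a normal domain are reflexive.
\end{proof}

\begin{rem}
For $d=2$, Corollary \ref{refl} says that all finitely generated reflexive modules lie in $\add F^e_*R$.
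In higher dimension, Theorem \ref{mthm} applies whether or not $R$ is of finite Cohen--Macaulay representation type or of finite $F$-representation type.
\end{rem}

\section{Noncommutative resolutions and $F$-pure rings}
Both theorems of this section are proved by showing that certain composites of coghost maps vanish.
We use the converse coghost lemma of Oppermann and \v{S}\v{t}ov\'{\i}\v{c}ek \cite[Theorem 24]{OS}.
It states that if $G,X\in\db(R)$ and $X\notin\langle G\rangle_n$, then some composite of $n$ $G$-coghost morphisms in $\db(R)$ ending at $X$ is nonzero.
The following reduction to perfect complexes is a form of the main idea of \cite{LO}.

\begin{lem}\label{perf}
Let $G\in\db(R)$ and $n>0$.
If every composite of $n$ $G$-coghost morphisms between perfect complexes is zero, then $\db(R)=\langle G\rangle_n$.
\end{lem}
\begin{proof}
Suppose not.
Then there are $G$-coghost morphisms $f_i:X_{i-1}\to X_i$ in $\db(R)$, for $1\le i\le n$, with nonzero composite.
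Represent each $X_i$ by a complex of finitely generated projective modules which is zero in large degrees, and each $f_i$ by a chain map.
Let $P_i\subseteq X_i$ be the subcomplex formed by the terms of degree at least $-b_i$, where $b_0\le\cdots\le b_n$ are chosen successively as follows.

First take $b_0$ so large that $\hom_{\db(R)}(X_0/P_0,X_n)=0$.
Then the composite $P_0\to X_n$ is nonzero.
Suppose that $P_{i-1}$ has been chosen.
Only finitely many $j$ satisfy $\hom_{\db(R)}(P_{i-1},G[j])\ne0$.
Take $b_i$ so large that $\hom_{\db(R)}(X_i/P_i,G[j+1])=0$ for these $j$.
For such $j$, each morphism $P_i\to G[j]$ extends to $X_i$.
Hence the restriction $P_{i-1}\to P_i$ of $f_i$ is $G$-coghost.
The composite $P_0\to P_n$ is nonzero, contrary to the assumption.
\end{proof}

We work with a broad notion of resolution.

\begin{dfn}\label{def_ncr}
Let $R$ be a domain with fraction field $K$.
A {\em noncommutative resolution} of $R$ is a module-finite $R$-algebra $\Lambda$ of finite global dimension, together with a finitely generated left $\Lambda$-module $G$, such that $\dim_K\varepsilon(K\otimes_RG)=1$ for some idempotent $\varepsilon\in K\otimes_R\Lambda$.
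\end{dfn}

This includes the two usual notions.
If $G$ is a faithful finitely generated $R$-module and $\Lambda=\End_R(G)$ has finite global dimension, take for $\varepsilon$ a projection of rank one.
If $\Lambda$ is module-finite of finite global dimension and $\varepsilon\Lambda\varepsilon=R$ for an idempotent $\varepsilon\in\Lambda$, take $G=\Lambda\varepsilon$.

Let $\Lambda$ be as above, and let $N$ be a bounded complex of finitely generated projective $\Lambda$-modules.
By a {\em Postnikov filtration} of $N$ we mean a chain of subcomplexes $W_a\subseteq W_{a+1}$, for $a\in\mathbb Z$, with the following properties:
\begin{itemize}
\item each $W_a$ is degreewise a direct summand of $N$, with $W_a=0$ for $a\ll0$ and $W_a=N$ for $a\gg0$;
\item $W_a/W_{a-1}$ is zero in degrees greater than $a$ and has cohomology only in degree $a$.
\end{itemize}
Then $\H^i(N/W_a)=0$ for $i\le a$, and both $\H^a(W_a/W_{a-1})$ and $\H^a(N/W_{a-1})$ are identified with $\H^a(N)$.
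Each $\H^a(N)$ has a finite resolution by finitely generated projective modules, and $\tau^{\le a}N$ is a cone of a morphism $\H^a(N)[-a-1]\to\tau^{\le a-1}N$.
Taking iterated mapping cones, we see that $N$ is homotopy equivalent to a complex with a Postnikov filtration.

\begin{lem}\label{filt}
Let $N$ and $N'$ be complexes with Postnikov filtrations $W$ and $W'$.
\begin{enumerate}[\rm(1)]
\item
A chain map $f:N\to N'$ which is zero on cohomology is homotopic to one that sends $W_a$ into $W'_{a-1}$ for all $a$.
\item
Let $C$ be a complex of flat $R$-modules concentrated in degrees $-d,\dots,0$.
Any chain map $f:N\to N'\otimes_RC$ is homotopic to one that sends $W_a$ into $W'_{a+d}\otimes_RC$ for all $a$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $L$ for the target of $f$, and set $V_a=W'_{a-1}$ in (1) and $V_a=W'_{a+d}\otimes_RC$ in (2).
Suppose that $f(W_b)\subseteq V_b$ for all $b<a$, and consider the induced map $\bar f:W_a/W_{a-1}\to L/V_a$.
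Its source is a bounded complex of projective modules in degrees at most $a$.
In (2), the target has no cohomology in degrees at most $a$.
In (1), the target has no cohomology in degrees less than $a$, and $\H^a(\bar f)=\H^a(f)=0$.
In both cases $\bar f$ is null-homotopic.

Lift a null-homotopy to a graded map $h:N\to L$ which vanishes on $W_{a-1}$.
Then $f-(\partial h+h\partial)$ agrees with $f$ on $W_{a-1}$ and sends $W_a$ into $V_a$.
The assertions follow by induction on $a$.
\end{proof}

\begin{thm}\label{ncr}
Let $R$ be a normal Gorenstein domain of finite Krull dimension $d$, and let $(\Lambda,G)$ be a noncommutative resolution of $R$.
Then $\db(R)=\langle G\rangle_{d+1}$.
Consequently, $\gt(G)=\dim\db(R)=d$.
\end{thm}
\begin{proof}
For a perfect complex $P$ with dual $P^*=\hom_R(P,R)$, we have $\hom_{\db(R)}(P,G[i])=\H^i(G\otimes_RP^*)$.
By Lemma \ref{perf} and duality, it is enough to prove the following.
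If $u_i:P_{i-1}\to P_i$, for $1\le i\le d+1$, are chain maps of perfect complexes such that each $G\otimes_Ru_i$ is zero on cohomology, then $u=u_{d+1}\cdots u_1$ is null-homotopic.
Assume that it is not.

{\em Step 1. We detect $u$ by a trace.}
There are a maximal ideal $\m$ and a homomorphism from $\H^0\hom_R(P_0,P_{d+1})$ to the injective hull $E$ of $R/\m$ which is nonzero on $u$.
The trace pairing gives an isomorphism of complexes
\[
\hom_R(P_{d+1},P_0\otimes_RE)\cong\hom_R(\hom_R(P_0,P_{d+1}),E).
\]
Since $R_\m$ is Gorenstein, the \v{C}ech complex on a system of parameters of $R_\m$, suitably shifted, is a flat resolution $C$ of $E$ concentrated in degrees $-d,\dots,0$.
As $E$ is injective, we obtain a chain map $v:P_{d+1}\to P_0\otimes_RC$ such that $x=vu$ satisfies
\[
\tr(x)\ne0\quad\text{in }\H^0(C)=E.
\]
Here $\tr:\hom_R(P_0,P_0\otimes_RC)=\End_R(P_0)\otimes_RC\to C$ is induced by the alternating sum of the traces on the terms of $P_0$.

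{\em Step 2. We extend the trace to $\Lambda$.}
Let $K$ and $\varepsilon$ be as in Definition \ref{def_ncr}.
For a finitely generated projective $\Lambda$-module $T$ and $\phi\in\End_\Lambda(T)$, let $t(\phi)$ be the trace of $\phi$ on the $K$-vector space $\varepsilon(K\otimes_RT)$.
The endomorphism $\phi$ is integral over $R$, and $R$ is normal, so $t(\phi)\in R$.
The function $t$ is $R$-linear and satisfies $t(\phi\psi)=t(\psi\phi)$ for all $\psi:T\to T'$ and $\phi:T'\to T$.
For a bounded complex $N$ of finitely generated projective $\Lambda$-modules, the alternating sum of $t$ therefore defines a chain map
\[
\Tr:\hom_\Lambda(N,N\otimes_RC)=\End_\Lambda(N)\otimes_RC\longrightarrow C.
\]
The class in $\H^0(C)$ of the trace of a chain map depends only on its homotopy class.
By the cyclic property of $t$, it is unchanged when the map is transported along a homotopy equivalence of $N$.

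Let $\widetilde G$ be a finite resolution of $G$ by finitely generated projective $\Lambda$-modules.
The functor $\varepsilon(K\otimes_R-)$ is exact, so $\sum_i(-1)^it(1_{\widetilde G^i})=\dim_K\varepsilon(K\otimes_RG)=1$.
Hence the chain map $1\otimes x:\widetilde G\otimes_RP_0\to\widetilde G\otimes_RP_0\otimes_RC$ satisfies
\[
\Tr(1\otimes x)=\tr(x)\ne0\quad\text{in }\H^0(C).
\]

{\em Step 3. We show that this trace is zero.}
Replace each $\widetilde G\otimes_RP_i$ by a homotopy equivalent complex $N_i$ with a Postnikov filtration.
The maps $N_{i-1}\to N_i$ induced by $u_i$ are zero on cohomology.
By Lemma \ref{filt}(1), we may assume that each of them lowers the filtration index by one.
By Lemma \ref{filt}(2), we may assume that the map $N_{d+1}\to N_0\otimes_RC$ induced by $v$ raises the index by at most $d$.
The composite $y:N_0\to N_0\otimes_RC$ then sends $W_a$ into $W_{a-1}\otimes_RC$ for all $a$.
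With respect to a degreewise splitting of the filtration, all diagonal blocks of $y$ are zero.
Thus $\Tr(y)=0$, contradicting Step 2.

We conclude that $\gt(G)\le d$.
The lower bound is \cite[Corollary 2.5]{Mif}.
\end{proof}

We turn to $F$-pure rings.
A ring of characteristic $p$ is {\em perfect} if its Frobenius is bijective.
The next lemma is well known; compare \cite[Section 3]{BS}.

\begin{lem}\label{flat}
Let $A$ be a perfect ring, and let $J$ be the radical of an ideal generated by $n$ elements.
Then the $A$-module $A/J$ has flat dimension at most $n$.
\end{lem}
\begin{proof}
For $y\in A$, put $J_y=\bigcup_ey^{1/p^e}A$.
The elements $y^{1/p^e}$ give a surjection onto $J_y$ from the colimit of the sequence $A\to A\to\cdots$ whose $e$-th map is multiplication by $y^{1/p^e-1/p^{e+1}}$.
It is injective: if $y^{1/p^e}z=0$, then $y^{1/p^{e+1}}z=0$ because $A$ is reduced.
So $J_y$ is flat.
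The same description over a perfect $A$-algebra $A'$ shows that $J_y\otimes_AA'\to A'$ is injective.
Thus $(A/J_y)\Lotimes_AA'\cong A'/J_yA'$, and this ring is again perfect.
If $J$ is the radical of $(y_1,\dots,y_n)$, then $J=J_{y_1}+\cdots+J_{y_n}$.
By induction, $A/J$ is the derived tensor product of the $n$ modules $A/J_{y_i}$, each of flat dimension at most one.
\end{proof}

\begin{thm}\label{fpure}
Let $R$ be an $F$-pure algebra of finite type over a perfect field $k$ of characteristic $p>0$, and set $d=\dim R$.
Then $\db(R)=\langle F^e_*R\rangle_{2d+1}$ for all $e\gg0$.
Consequently, $d\le\dim\db(R)\le2d$.
\end{thm}
\begin{proof}
The ring $R$ is reduced, so we may identify $F^e_*R$ with $R_e=R^{1/p^e}$.
Put $R_\infty=\bigcup_eR_e$ and $n=2d$.
For $0\le e\le\infty$, put $T_e=R_e\otimes_kR_e$.
Then $T=T_0$ is noetherian of dimension $n$, and $T_\infty$ is its perfection.
The kernel of $T_\infty\to R_\infty$ is the radical of $IT_\infty$, where $I$ is the kernel of $T\to R$.
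In a noetherian local ring of dimension at most $n$, every proper ideal has the same radical as an ideal generated by $n$ elements.
Applying Lemma \ref{flat} to the localizations of $T_\infty$, we find that $R_\infty$ has flat dimension at most $n$ over $T_\infty$.

Consider the bar resolution of $R_e$ over $T_e$, with terms $B_{e,j}=R_e^{\otimes_k(j+2)}$, and truncate it to an exact sequence
\[
0\to L_e\to B_{e,n}\to\cdots\to B_{e,0}\to R_e\to0.
\]
The sequence for $e=\infty$ is the colimit of those for finite $e$.
Let $\theta_e\in\Ext_T^{n+1}(R,L_e)$ be the pullback of its class along $R\to R_e$.
The $T_\infty$-module $L'=B_{\infty,n}/L_\infty$ is flat, and $\theta_\infty$ is the image of an element $\theta'\in\Ext^n_T(R,L')$ under the connecting map.
By Lazard's theorem, $L'$ is a filtered colimit of free $T_\infty$-modules.
The functors $\Ext^i_T(R,-)$ commute with filtered colimits.
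So $\theta'$ is induced by a map to $L'$ from a free $T_\infty$-module.
Such a map lifts to $B_{\infty,n}$, and hence $\theta_\infty=0$.
Commuting with colimits once more, we get $\theta_e=0$ for all finite $e\gg0$.

Fix such an $e$, and let $B$ be the complex $B_{e,n}\to\cdots\to B_{e,0}$ in degrees $-n,\dots,0$.
The vanishing of $\theta_e$ means that $R\to R_e$ factors through $B$ in $\D(T)$.
An $R$-linear splitting of $R\to R_e$ is $T$-linear, because $T$ acts on both modules through $R$.
Thus $R$ is a direct summand of $B$ in $\D(T)$.
It follows that any perfect complex $P$ is a direct summand of $B\otimes_RP$ in $\D(R)$.
This complex has a filtration with $n+1$ layers, each of the form $R_e\otimes_kV$ for a complex $V$ of $k$-vector spaces.
So each layer is a direct sum of shifts of $R_e$.

Perfect complexes are compact in $\D(R)$.
Hence an $R_e$-coghost morphism between perfect complexes annihilates every morphism to such a direct sum.
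By induction on the number of layers, a composite of $n+1$ of these morphisms ending at $P$ annihilates every morphism $P\to B\otimes_RP$, and so is zero.
Lemma \ref{perf} gives $\db(R)=\langle R_e\rangle_{n+1}$, and the lower bound is \cite[Corollary 2.5]{Mif}.
\end{proof}

\section{Examples}
We apply the three theorems to some familiar rings.

\begin{ex}
Let $k$ be an algebraically closed field of characteristic $p>0$.
The following rings are strongly $F$-regular, so Theorem \ref{mthm} gives $\dim\db(R)=\dim R$ for them and for their localizations.
\begin{enumerate}[\rm(1)]
\item
$F$-finite rings which are direct summands of $F$-finite regular rings \cite{HH}, such as rings of invariants of linear actions of linearly reductive groups over $k$.
\item
Generic determinantal rings and Pl\"ucker coordinate rings of Grassmannians over $k$ \cite{HH2}.
\item
Coordinate rings of affine open subsets of Schubert varieties over $k$ \cite{LRT}.
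\item
Locally acyclic cluster algebras over $k$ \cite{BMRS}.
\end{enumerate}
The same holds for the reductions modulo all large primes of an affine variety with Kawamata log terminal singularities in characteristic zero \cite{Tak}.
\end{ex}

\begin{ex}
Let $H$ be a reductive group over an algebraically closed field $k$ of characteristic zero, $V$ a finite-dimensional representation, and $R=k[V]^H$.
\v{S}penko and Van den Bergh \cite{SV} showed that there is a finite-dimensional representation $U$, containing the trivial one, for which $\Lambda=(\End_k(U)\otimes_kk[V])^H$ has finite global dimension.
The projection onto a trivial summand of $U$ is an idempotent $\varepsilon$ with $\varepsilon\Lambda\varepsilon=R$.
Since $R$ is a normal domain, Theorem \ref{ncr} gives
\[
\dim\db(k[V]^H)=\dim k[V]^H
\]
whenever $R$ is Gorenstein.
This is the case for every $V$ if $H$ is connected and semisimple \cite{HR}.
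\end{ex}

\begin{ex}
A Stanley--Reisner ring $R$ over a perfect field of prime characteristic is $F$-pure.
By Theorem \ref{fpure}, one has $\dim\db(R)\le2\dim R$, however many vertices the simplicial complex has.
\end{ex}

\begin{rem}
A complete local ring $R$ which is a complete intersection of codimension $c$ satisfies $\dim\db(R)\ge c-1$ by \cite[Corollary 5.10]{BIKO}.
This shows that two of our hypotheses cannot be omitted.
\begin{enumerate}[\rm(1)]
\item
The ring $k[\![t^8,t^{12},t^{14},t^{15}]\!]$ is a one-dimensional complete intersection domain of codimension three, and $k[\![t]\!]$ is a noncommutative resolution of it.
Its derived category has Rouquier dimension at least two.
So Theorem \ref{ncr} fails without normality.
\item
The ring $k[x_1,\dots,x_c]/(x_1^2,\dots,x_c^2)$ has Krull dimension zero, while its derived category has Rouquier dimension at least $c-1$.
So Theorem \ref{fpure} fails without $F$-purity.
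\end{enumerate}
\end{rem}

\end{document}
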